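\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[left=2.3cm,right=2.3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{mainconj}{Main Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\bE}{\mathbf E}
\newcommand{\m}{\mathfrak m}
\newcommand{\gr}{\mathrm{gr}}
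\newcommand{\fd}{\mathrm{fd}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\Cone}{Cone}

\title[Monodromy of hypersurface singularities and mutation]{Monodromy of hypersurface singularities and\\ mutation of quivers with potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
R.~Casals has shown that the quiver mutation class of a malleable real Morsification of a plane curve singularity determines its integral monodromy module. We extend this to every isolated hypersurface singularity, in any number of variables, and to every Morsification, real or not. The quiver is taken with its potential, and mutation equivalence can be weakened to an equivalence of the associated Calabi--Yau categories. The conclusion is also stronger: we recover the derived Fukaya--Seidel category, hence the integral Seifert form and, in four or more variables, the topological type. For real Morsifications of plane curves the potential can be discarded, and malleability is not needed. The key step shows that the Fukaya--Seidel category of a singularity has no non-trivial weight grading. It rests on Hartogs extension for a plurisubharmonic function on the base of the miniversal unfolding.
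\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

S.~Fomin, P.~Pylyavskyy, E.~Shustin and D.~Thurston attach a quiver $Q(D)$ to the divide $D$ of a real Morsification of a plane curve singularity, and they predict the following.

\begin{mainconj}[{\cite[Conjecture 5.5]{FPST}}]
For two real Morsifications of plane curve singularities, these conditions are equivalent:
\begin{itemize}
\item[$(i)$] the complex topological types of the singularities agree;
\item[$(ii)$] the two quivers lie in one mutation class.
\end{itemize}
\end{mainconj}

Towards $(ii)\Longrightarrow(i)$, R.~Casals \cite{Ca} proved that the mutation class of $Q(D)$ determines the integral monodromy module, provided that $D$ is malleable. That theorem has three restrictions: the singularity is a plane curve, the Morsification is real, and the divide is malleable. This article removes all three.

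Let $f:(\C^n,0)\to(\C,0)$ be an isolated singularity and let $d\geq2$ be an integer. A Morsification of $f$, with a distinguished basis of vanishing cycles, defines a graded quiver with potential (QP). Its vertices are the vanishing cycles, its arrows come from their Floer cohomology, and its potential counts holomorphic polygons. The QP has a $d$-Calabi--Yau category $\cD_d(f)$, which mutation does not change; see Section~\ref{ssec:QP}. For a divide $D$ and $d=3$, the quiver is $Q(D)$ and the potential is the signed sum of its triangles. Our main result is the following.

\begin{mainthm}
Let $f,g:(\C^n,0)\to(\C,0)$ be isolated singularities, with arbitrary Morsifications and distinguished bases, and let $d\ge2$. Suppose that their quivers with potential are mutation equivalent or, more generally, that $\cD_d(f)$ and $\cD_d(g)$ are quasi-equivalent. Then $f$ and $g$ have equivalent derived Fukaya--Seidel categories. In particular, they have isomorphic integral Seifert forms and isomorphic integral monodromy modules.
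\end{mainthm}

The first consequence is the analogue of $(ii)\Longrightarrow(i)$ in higher dimensions.

\begin{corollary}\label{cor:top}
If $n\geq4$, then the singularities $f$ and $g$ of the Main Theorem have the same embedded topological type.
\end{corollary}

For divides we show that the quiver determines the potential. Hence the Main Theorem contains the theorem of \cite{Ca}, without its hypothesis on the divide.

\begin{corollary}\label{cor:curves}
Let $D$ and $D'$ be the divides of any two real Morsifications of plane curve singularities. If $Q(D)$ and $Q(D')$ are mutation equivalent, then the two singularities satisfy all the conclusions of the Main Theorem.
\end{corollary}

The difficulty is that a Calabi--Yau category does not display the monodromy: its Serre functor is a shift. The idea of \cite{Ca} is to restore the monodromy by means of a \emph{dilation}, which is an extra grading giving the potential weight one. A Morsification comes with such a grading, and the problem is to show that there is no other. In \cite{Ca} this is done for the planar quivers of plabic fences, whose faces generate all cycles and which have no parallel arrows. Malleability is what reduces a divide to that case. A general Morsification offers no such model: its quiver has parallel arrows in many degrees, and its potential is not known explicitly. Our proof uses no description of the quiver, and it has two steps.

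\begin{itemize}
\item[$(a)$] We show that every weight grading of the directed Fukaya category of $f$ is trivial up to vertex gauge (Theorem~\ref{thm:nograding}). For this we let the Morsification range over the miniversal unfolding, and we measure the shortest segment between critical values that carries a non-zero weight. The inverse of this length is plurisubharmonic and is locally bounded outside codimension two. It is therefore bounded near the origin, which is impossible because all the critical values collide there.

\item[$(b)$] We deduce that the dilation is unique (Theorem~\ref{thm:dilation}), by making two gradings commute. Any equivalence of Calabi--Yau categories then yields an equivalence of their graded versions, and the Fukaya--Seidel category is a Verdier quotient built from the graded version.
\end{itemize}

Step $(b)$ follows the strategy of \cite{Ca}. It draws on the graded mutations of C.~Amiot and S.~Oppermann \cite{AO}, on P.~Seidel's dilating actions and equivariant modules \cite{S4,S5}, and on a theorem of D.~Happel \cite{Ha}; see also \cite{FKQ}. Step $(a)$ is the main new ingredient. Its use of straight segments and their wall-crossing comes from \cite{CV,GMW}. The expectation that such data are governed by their behaviour along the discriminant appears in \cite{KS}.

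The result has two limitations. Except for divides, the potential is part of the data. Also, for $n=3$ and for reducible plane curves, the Seifert form gives the topological type only after squares of new variables have been added. The implication $(i)\Longrightarrow(ii)$ is not treated here.

Section~\ref{sec:prelim} collects the definitions and the published results that we use. Sections~\ref{sec:grading} and \ref{sec:dilation} carry out steps $(a)$ and $(b)$, and Section~\ref{sec:main} proves the Main Theorem. Section~\ref{sec:curves} treats plane curves, and Section~\ref{sec:comments} contains some comments.

\medskip
\noindent{\bf Conventions.} The ground field is $\C$. All $A_\infty$-categories and modules are $\Z$-graded and cohomologically unital. We write $\per\cA$ for the perfect modules over $\cA$, and $\Hom^*(X,Y)=\bigoplus_p\Hom(X,Y[p])$. The Milnor number of $f$ is $\mu$.\hfill$\Box$

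\section{Morsifications and their quivers with potential}\label{sec:prelim}

This section recalls the Fukaya--Seidel category of a singularity and defines $\cD_d(f)$.

\subsection{Exceptional collections}

A minimal finite-dimensional $A_\infty$-category $\cA$ with objects $E_1,\dots,E_\mu$ is \emph{directed} if $\cA(E_i,E_i)=\C$ and $\cA(E_i,E_j)=0$ for $i>j$. Its objects then form a full exceptional collection in $\per\cA$. Put
\[
L_EF:=\Cone\bigl(\Hom^*(E,F)\otimes E\to F\bigr).
\]
The braid group acts on full exceptional collections \cite{Bo}: the generator $\sigma_i$ replaces $(E_i,E_{i+1})$ by $(L_{E_i}E_{i+1},E_i)$. For an exceptional pair $(E,F)$, respectively an exceptional triple $(G,E,F)$, there are canonical isomorphisms
\begin{equation}\label{eq:homs}
\Hom^*(L_EF,E)\cong\Hom^*(E,F)^\vee[-1],\qquad \Hom^*(L_GE,L_GF)\cong\Hom^*(E,F).
\end{equation}

\subsection{The miniversal unfolding}

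Let $f_t$ be a miniversal unfolding of $f$. We restrict it to a Milnor ball, and we let $t$ range over a much smaller open ball $U\subset\C^\mu$. The following facts are classical; see \cite{AGV,He}.

\begin{enumerate}[label=(U\arabic*)]
\item\label{U1} The critical locus $Z=\{(x,t):df_t(x)=0\}$ is smooth. The projection $Z\to U$ is finite of degree $\mu$, with a single point over $t=0$. Being a small sublevel set of the analytic function $|t|^2$, the manifold $Z$ is contractible.

\item\label{U2} The parameters for which $f_t$ has fewer than $\mu$ distinct critical values form a hypersurface $K\subset U$. There is an analytic subset $K_2\subset K$, of codimension at least two in $U$, with the following property. Near a point of $K\setminus K_2$, the hypersurface is $\{s=0\}$ for a coordinate $s$, and exactly two critical values $u,u'$ collide. At a \emph{Maxwell point} they come from two Morse points, and $u-u'=s$. At a \emph{caustic point} they come from one $A_2$-point, and $(u-u')^2=s^3$. Over $U\setminus K_2$, the map $Z\to U$ is ramified only at these $A_2$-points, with index two.
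\end{enumerate}

We write $U^\circ=U\setminus K$. A \emph{Morsification} of $f$ is a function $f_t$ with $t\in U^\circ$.

\subsection{The Fukaya--Seidel category}

Let $t\in U^\circ$. Let $\gamma$ be a distinguished system of paths, joining the critical values of $f_t$ to a base point on the boundary of a disk that contains them. The vanishing cycles are Lagrangian spheres $V_1,\dots,V_\mu$ in the Milnor fiber. They are the objects of a directed category $\cA(t,\gamma)$, with morphisms $HF^*(V_i,V_j)$ for $i<j$. Adding the square of a new variable to $f$ does not change it \cite{S3}. We use three standard properties, for which we refer to \cite{S1}, \cite[Part III]{S2} and \cite[Section 2]{Kea}.

\begin{enumerate}[label=(F\arabic*)]
\item\label{F1} Up to quasi-isomorphism and shifts of its objects, $\cA(t,\gamma)$ is unchanged when $(t,\gamma)$ varies continuously. A Hurwitz move on $\gamma$ acts on it as the corresponding braid generator acts on the exceptional collection. Thus the \emph{derived Fukaya--Seidel category} $\cF(f):=\per\cA(t,\gamma)$ is independent of the choices, and it is constant in $\mu$-constant families.

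\item\label{F2} Let $t$ be close to a point of $K\setminus K_2$. Suppose that the paths $i$ and $i+1$ run side by side to the two colliding critical values. Then $\Hom^*(E_i,E_{i+1})$ is zero at a Maxwell point, where the two cycles are disjoint. It is one-dimensional at a caustic point, where they are the vanishing cycles of an $A_2$-singularity.

\item\label{F3} The Euler form on $K_0(\cF(f))$ is the Seifert form of $f$, up to a sign that depends only on $n$.
\end{enumerate}

If $S$ is the matrix of this form, then the monodromy has matrix $(-1)^nS^{-1}S^{\mathsf T}$, see \cite{AGV}. The \emph{integral monodromy module} is the Milnor lattice with this automorphism.

\subsection{The quiver with potential}\label{ssec:QP}

Fix $\cA=\cA(t,\gamma)$ and $d\geq2$.

\begin{definition}
Let $\cB_d(\cA):=\cA\oplus\cA^\vee[-d]$ be the trivial extension of $\cA$ by its shifted linear dual. We denote its objects by $S_1,\dots,S_\mu$, and we put $\cD_d(f):=\per\cB_d(\cA)$.\hfill$\Box$
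\end{definition}

Each $S_i$ is spherical, that is, $\Hom^*(S_i,S_i)=\C\oplus\C[-d]$. For $d=n+1$, the category $\cB_d(\cA)$ is the Fukaya category of the vanishing cycles in the Milnor fiber of $f(x)+zw$, by \cite{S3}.

The category $\cB_d(\cA)$ is equivalent data to a graded QP. The arrows from $i$ to $j\ne i$ are dual to a basis of $\Hom^*(S_i,S_j)$, and an element of degree $p$ gives an arrow of degree $1-p$. The arrows come in pairs $a,a^*$, with $a$ coming from $\cA$. The potential is $W=\sum_a\pm a^*\,\partial a$, where $\partial$ is dual to the operations of $\cA$. The complete Ginzburg dg algebra of this QP is the Koszul dual of $\cB_d(\cA)$, see \cite{Ke} and \cite[Appendix]{KY}.

Mutation is defined when all arrows have non-positive degree. For any Morsification and all large $d$, this can be arranged by shifting the $E_i$. For divides it holds already for $d=3$. In this situation $\cD_d(f)$ is the finite-dimensional derived category of the Ginzburg algebra, and the $S_i$ are its simple modules. A mutation induces a Morita equivalence of Ginzburg algebras, by \cite[Theorem 3.2]{KY} for $d=3$ and by \cite{Op} in general. It thus suffices to prove the Main Theorem under its second hypothesis, which makes sense for all $d\ge2$.

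\section{Weight gradings of the Fukaya--Seidel category}\label{sec:grading}

\begin{definition}
A \emph{weight grading} of an $A_\infty$-category is a second $\Z$-grading of its morphism spaces that is preserved by all operations. A \emph{vertex gauge} chooses an integer $h(X)$ for each object and adds $h(Y)-h(X)$ to the weights of morphisms from $X$ to $Y$.\hfill$\Box$
\end{definition}

The whole of this section is devoted to the following result.

\begin{theorem}\label{thm:nograding}
Let $\cA$ be a directed category that is $A_\infty$-isomorphic to $\cA(t_*,\gamma_*)$, for a Morsification of an isolated singularity. Then every weight grading of $\cA$ becomes zero after a vertex gauge.
\end{theorem}

Fix such a grading. Let $\per^{\gr}\cA$ be the category of perfect weight-graded modules, with weight shifts $\langle r\rangle$. For two of its objects, the space $\Hom^*$ of the underlying modules is weight-graded. The cones $L_EF$ and the isomorphisms \eqref{eq:homs} respect weights. The object $L_EF$ does not change when the weight of $E$ is shifted, and $L_E(F\langle r\rangle)=(L_EF)\langle r\rangle$.

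A \emph{graded collection} is a sequence in $\per^{\gr}\cA$ that becomes a full exceptional collection when weights are forgotten. We take its objects up to isomorphism and cohomological shift. The group $\Z^\mu$ acts freely on graded collections by weight shifts. The braid group acts as well, and it normalizes $\Z^\mu$ by permuting the factors. A vertex gauge amounts to replacing $\bE=(E_1,\dots,E_\mu)$ by another element of its $\Z^\mu$-orbit.

\subsection{Fixing the vertex gauge}

The gauge is selected by the topology of the critical locus.

\begin{lemma}\label{lem:gauge}
After a vertex gauge, there are graded collections $\bE(t,\gamma)$, indexed by all $t\in U^\circ$ and all distinguished systems $\gamma$, such that:
\begin{enumerate}
\item $\bE(t_*,\gamma_*)=\bE$, the assignment is locally constant, and it turns Hurwitz moves into the action of the braid generators;
\item in the situation of \ref{F2}, the space $\Hom^*(E_i,E_{i+1})$ of $\bE(t,\gamma)$ lies in weight zero.
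\end{enumerate}
\end{lemma}

\begin{proof}
Transport along a loop in $U^\circ$ changes $\gamma_*$ by a braid. For Part (1), we must find an element of $\Z^\mu\cdot\bE$ that is fixed by all these braids.

The group $\pi_1(U^\circ)$ is generated by meridians of $K$. By \ref{U2}, a meridian acts as $b^{-1}\sigma_i^mb$, where $b$ leads to a system as in \ref{F2}. Here $m=2$ at a Maxwell point and $m=3$ at a caustic point. Let $E,F$ be the objects of $b\bE$ in positions $i,i+1$. By \ref{F1}, the dimension of $\Hom^*(E,F)$ is the one given in \ref{F2}.

In the Maxwell case $\Hom^*(E,F)=0$. So $\sigma_i$ exchanges the two objects, and $\sigma_i^2$ fixes every weight shift of $b\bE$. In the caustic case, shift $F$ so that the generator of $\Hom^*(E,F)$ has degree and weight zero, and let $G$ be its cone. Up to cohomological shifts, $\sigma_i$ acts by
\[
(E,F)\longmapsto(G,E)\longmapsto(F,G)\longmapsto(E,F).
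\]
Hence
\begin{equation}\label{eq:cube}
\sigma_i^3\bigl(E\langle r\rangle,F\langle r'\rangle\bigr)=\bigl(E\langle r'\rangle,F\langle r\rangle\bigr),
\end{equation}
and the other objects are unchanged.

It follows that $\pi_1(U^\circ)$ preserves the orbit $\Z^\mu\cdot\bE$. A loop permutes the coordinates of this orbit as it permutes the critical points, and it adds constants to them. Such an action defines a principal $\Z$-covering of $Z^\circ$, the preimage of $U^\circ$ in $Z$. Its fiber over the $j$th critical point of $f_{t_*}$ is the set of weight shifts of $E_j$.

Consider a meridian of a component of the hypersurface $Z\setminus Z^\circ$. If $Z\to U$ is unramified along that component, the meridian projects to a meridian of $K$. Then we are either in the Maxwell case, or in the caustic case at a position other than $i,i+1$. If $Z\to U$ is ramified there, the meridian projects to the square of a caustic meridian. In every case the computation above shows that the covering has trivial monodromy.

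By \ref{U1}, these meridians normally generate $\pi_1(Z^\circ)$. So the covering has a section, and a section is a fixed element of $\Z^\mu\cdot\bE$. This proves Part (1). A fixed collection has $r=r'$ in \eqref{eq:cube}, which proves Part (2).
\end{proof}

\subsection{Pure arcs}

Let $t\in U^\circ$. An \emph{arc} is an isotopy class of embedded paths that join two critical values of $f_t$ and avoid the others. Two consecutive paths of a distinguished system determine an arc, obtained by pushing their union off the base point. Every arc arises in this way.

\begin{definition}
The arc determined by the paths $i,i+1$ of $\gamma$ is \emph{pure} if, for the collection $\bE(t,\gamma)$, the space $\Hom^*(E_i,E_{i+1})$ lies in weight zero.\hfill$\Box$
\end{definition}

\begin{lemma}\label{lem:pure}
\leavevmode
\begin{enumerate}
\item Purity depends only on the arc, and it is preserved when the arc is transported along a path in $U^\circ$.
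\item Let an embedded path between two critical values pass through exactly one other critical value $v$, which cuts it into two pure arcs. Push it off $v$ to the left and to the right. Then the two resulting arcs are both pure or both impure.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that two systems determine the same arc. Contracting the arc to a point turns them into distinguished systems for $\mu-1$ points, and these are related by Hurwitz moves. So the original systems are related by moves of the following three kinds, and their inverses. The first kind leaves the two paths unchanged. The second carries both of them across a third critical value. The third is the Hurwitz move on the two paths themselves. These moves replace the pair $(E,F)$ by $(E,F)$, by $(L_GE,L_GF)$ and by $(L_EF,E)$, respectively. By \eqref{eq:homs}, each preserves purity. The statement on transport follows from Lemma~\ref{lem:gauge}(1).

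For Part (2), choose a system with three consecutive objects $(E,G,F)$ such that the pairs $(E,G)$ and $(G,F)$ correspond to the two halves of the path. The two pushed-off arcs correspond to the pair $(E,F)$ in $(L_EG,E,F)$ and to the pair $(E,L_GF)$ in $(E,L_GF,G)$. There is an exact triangle of weight-graded spaces
\[
\Hom^*(G,F)\otimes\Hom^*(E,G)\longrightarrow\Hom^*(E,F)\longrightarrow\Hom^*(E,L_GF).
\]
The first term lies in weight zero. So the other two agree in every non-zero weight.
\end{proof}

\subsection{The shortest impure segment}

Let $u,u'$ be critical values of $f_t$. A \emph{straight arc} from $u$ to $u'$ follows the line segment between them, and it passes each critical value in the interior of the segment on one side or the other. We call the pair $\{u,u'\}$ \emph{impure} if some straight arc between them is impure. Define
\begin{equation}
\boxed{\ \psi(t):=\max\Bigl\{\,|u-u'|^{-1}\ :\ \{u,u'\}\text{ is an impure pair for }f_t\Bigr\},\ }
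\end{equation}
with $\psi(t):=0$ if there is no impure pair.

\begin{lemma}\label{lem:psh}
Either $\psi$ vanishes identically, or it is a positive plurisubharmonic function on $U^\circ$.
\end{lemma}

\begin{proof}
Fix $t_0\in U^\circ$. Near $t_0$ the critical values are holomorphic functions of $t$. For $t$ close to $t_0$, every straight arc at $t$ is the transport of a straight arc at $t_0$. So a pair that is not impure at $t_0$ is not impure at $t$. In particular, the set $\{\psi=0\}$ is open.

Suppose that $\psi(t_0)>0$, and let $P$ be the set of impure pairs of minimal distance at $t_0$. Take a pair in $P$. Any two of its straight arcs are related by changing sides at one interior critical value at a time. At each change, the two halves are straight arcs for strictly closer pairs, so they are pure. By Lemma~\ref{lem:pure}(2), \emph{all} straight arcs of this pair are impure. Hence the pair remains impure for $t$ close to $t_0$. The impure pairs outside $P$ are strictly farther apart. Therefore
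\[
\psi(t)=\max_{\{u,u'\}\in P}|u(t)-u'(t)|^{-1}
\]
near $t_0$, and this function is positive, continuous and plurisubharmonic. The lemma follows because $U^\circ$ is connected.
\end{proof}

\begin{proposition}\label{prop:vanish}
The function $\psi$ vanishes identically.
\end{proposition}

\begin{proof}
Suppose that it is positive. Near a point of $K\setminus K_2$, only one pair of critical values becomes close. This pair has a single straight arc, which is pure by Lemma~\ref{lem:gauge}(2). So $\psi$ is bounded near that point.

We now use two extension theorems of H.~Grauert and R.~Remmert \cite{GR}. A plurisubharmonic function on the complement of a proper analytic subset extends across it if the function is locally bounded above, and it always extends if the subset has codimension at least two. Thus $\psi$ extends to a plurisubharmonic function on $U\setminus K_2$, and then on $U$. In particular, it is bounded above near $t=0$.

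On the other hand, all the critical values of $f_t$ tend to $0$ as $t\to0$. Since $f_t$ always has an impure pair, $\psi(t)\to\infty$. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:nograding}}

Fix the gauge of Lemma~\ref{lem:gauge}, and take $t=t_*$. Choose a real linear function $\ell$ on $\C$ that separates the critical values. Call an arc \emph{monotone} if $\ell$ is strictly monotone along one of its representatives. Such an arc is determined by its endpoints and by the side on which it passes each critical value that is intermediate for $\ell$.

We claim that all monotone arcs are pure, and we argue by induction on the number of intermediate values. A straight arc with the given endpoints is monotone, and it is pure by Proposition~\ref{prop:vanish}. Any other monotone arc is obtained from it by changing one side at a time. At each change the two halves are pure by induction, so Lemma~\ref{lem:pure}(2) proves the claim.

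Let $\gamma$ be the distinguished system whose paths leave the critical values along parallel level rays of $\ell$. Take $i<j$ in the collection $\bE(t,\gamma)$. Moving the objects between $E_i$ and $E_j$ to the left of $E_i$ changes neither $E_i$ nor $E_j$. It makes them consecutive, and their arc is monotone. Hence all morphisms in $\bE(t,\gamma)$ have weight zero. The same then holds for all objects built from this collection by cones of weight-zero morphisms. This applies to $\bE$, which lies in the same braid orbit.\hfill$\Box$

\section{Uniqueness of the dilation of a Morsification}\label{sec:dilation}

We now pass from $\cA$ to its trivial extension. The next definition is the Koszul dual form of the one in \cite{Ca}.

\begin{definition}
Let $\cC$ be a minimal $A_\infty$-category that is $A_\infty$-isomorphic to $\cB_d(\cA)$. A \emph{dilation} of $\cC$ is a weight grading for which every line $\Hom^d(S_i,S_i)$ has weight one. The \emph{standard dilation} of $\cB_d(\cA)$ gives $\cA$ weight zero and $\cA^\vee[-d]$ weight one.\hfill$\Box$
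\end{definition}

\begin{theorem}\label{thm:dilation}
Let $\cA=\cA(t,\gamma)$ for a Morsification of an isolated singularity. Let $\cC$ be as above, with any dilation. After a vertex gauge, there is a weight-preserving $A_\infty$-isomorphism between $\cC$ and $\cB_d(\cA)$ with its standard dilation.
\end{theorem}

\subsection{Gradings as torus actions}

A minimal finite-dimensional $A_\infty$-category is the same as a differential without linear term on the completed path algebra of the dual graded quiver. Let $\m$ be the arrow ideal. The $A_\infty$-isomorphisms that fix the objects are the continuous dg isomorphisms that fix the idempotents.

A weight grading defines an action of $\Gm$ on this dg algebra. Conversely, suppose that a torus acts on it, algebraically modulo each power of $\m$. An equivariant splitting of $\m\to\m/\m^2$ provides homogeneous generators. They define an $A_\infty$-category graded by the characters of the torus, which is unique up to graded isomorphism. The same dictionary applies to minimal finite-dimensional modules.

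Let $H_N$ be the linear algebraic group of dg automorphisms modulo $\m^{N+1}$ that fix the idempotents. The images in $H_N$ of the groups $H_M$, $M\geq N$, form a descending chain of closed subgroups. Let $G_N$ be its eventual value. The full automorphism group is $\varprojlim G_N$, and the maps $G_{N+1}\to G_N$ are surjective with unipotent kernels.

\begin{lemma}\label{lem:tori}
Let $G=\varprojlim G_N$ for complex linear algebraic groups whose transition maps are surjective with unipotent kernels. Then $G$ contains a torus $T$ that maps isomorphically onto a maximal torus of each $G_N$. Every cocharacter of $G$ is conjugate to a cocharacter of $T$.
\end{lemma}

\begin{proof}
Let $T_N$ be a maximal torus of $G_N$. Its preimage in $G_{N+1}$ is a connected solvable group, whose unipotent radical is the kernel of $G_{N+1}\to G_N$. Its maximal tori are maximal in $G_{N+1}$, map isomorphically onto $T_N$, and are conjugate under that kernel. Choosing one at each stage gives $T$.

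Given a cocharacter, conjugate it so that its image in $G_1$ lies in $T_1$. If its image in $G_N$ lies in $T_N$, then an element of $\ker(G\to G_N)$ conjugates its image in $G_{N+1}$ into $T_{N+1}$. The product of these elements converges in $G$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:dilation}}

Identify the dg algebras dual to $\cC$ and to $\cB_d(\cA)$. The standard dilation and the given one are then cocharacters $\lambda$ and $\nu$ of its automorphism group. By Lemma~\ref{lem:tori}, we can change the identification so that they commute. We obtain a minimal $A_\infty$-category $\cC'$ with two weight gradings. With the weights $\lambda$ it is isomorphic to $\cB_d(\cA)$, and with the weights $\nu$ it is isomorphic to $\cC$.

The part of $\cC'$ with $\lambda=0$ is a directed category isomorphic to $\cA$, and $\nu$ is a weight grading of it. By Theorem~\ref{thm:nograding}, after a vertex gauge we have $\nu=0$ on this part. Next, composition gives perfect pairings
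\[
\cC'(S_j,S_i)_{\lambda=1}\otimes\cC'(S_i,S_j)_{\lambda=0}\longrightarrow\Hom^d(S_i,S_i).
\]
The target has $\nu=1$. Hence $\nu=1$ on the part with $\lambda=1$, and the two gradings of $\cC'$ coincide.\hfill$\Box$

\subsection{Graded lifts of spherical objects}

To compare two dilations across an arbitrary equivalence, we need the following result of P.~Seidel \cite{S4}. We include a proof in the present language.

\begin{lemma}\label{lem:lift}
Let $\cB$ be a minimal finite-dimensional $A_\infty$-category with a weight grading. Let $X\in\per\cB$ satisfy $\Hom^0(X,X)=\C$ and $\Hom^1(X,X)=0$. Then $X$ is quasi-isomorphic to the underlying module of an object of $\per^{\gr}\cB$.
\end{lemma}

\begin{proof}
Represent $X$ by a minimal module, which is finite-dimensional. Let $G$ be the group of pairs $(z,\phi)$, where $z\in\Gm$ and $\phi$ is an $A_\infty$-isomorphism from $X$ to its pullback by the action of $z$ on $\cB$. As before, $G$ is an inverse limit of the kind considered in Lemma~\ref{lem:tori}.

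Differentiating the pulled-back module structure at $z=1$ gives a cocycle of degree one in the endomorphism complex of $X$. By hypothesis it is a coboundary. At every finite order, a primitive defines a Lie algebra element that projects to $1\in\operatorname{Lie}\Gm$. So each $G_N$ surjects onto $\Gm$. By Lemma~\ref{lem:tori}, some cocharacter of $G$ projects to $z\mapsto z^k$ with $k>0$.

This gives a model of $X$ with weights in $\frac1k\Z$. It is the direct sum of its parts indexed by the cosets of $\Z$. Since $\Hom^0(X,X)=\C$, only one coset occurs, and we shift it to $\Z$.

Finally, graded morphisms out of this module form a natural direct summand of all morphisms. They therefore commute with direct sums, so the graded module is perfect.
\end{proof}

\section{The proof of the Main Theorem}\label{sec:main}

Throughout this section, $\cB=\cB_d(\cA)$ carries its standard dilation. The bimodule $\cB^\vee$ is isomorphic to $\cB$, up to a shift by $d$ in degree and by one in weight. So for $P\in\per^{\gr}\cB$ and a finite-dimensional graded module $M$, there is a perfect pairing
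\begin{equation}\label{eq:CY}
\Hom^p(P,M)_{r}\otimes\Hom^{d-p}(M,P)_{1-r}\longrightarrow\C,
\end{equation}
where the subscripts denote weights.

\subsection{Recovering the directed category}

Let $D^{\gr}_{\fd}(\cB)$ be the derived category of weight-graded modules with finite-dimensional total cohomology. The following is the $A_\infty$-version of Happel's theorem \cite{Ha}.

\begin{proposition}\label{prop:happel}
For every directed category $\cA$, there is an equivalence $D^{\gr}_{\fd}(\cB)/\per^{\gr}\cB\simeq\per\cA$.
\end{proposition}

\begin{proof}
Let $\cM_r\subset D^{\gr}_{\fd}(\cB)$ consist of the modules concentrated in weight $r$. Only the weight-zero part of $\cB$ enters the weight-preserving morphism complexes between them. Also, finite-dimensional modules over a directed category are perfect. Hence $\cM_r\simeq\per\cA$.

Let $\cP_r$ be the thick subcategory generated by the representable modules $P$ with generator in weight $r$. Such a $P$ is concentrated in weights $r$ and $r+1$. Morphisms from $P$ to $M$ depend only on the weight $r$ part of $M$. By \eqref{eq:CY}, morphisms from $M$ to $P$ depend only on its weight $r+1$ part. Therefore
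\[
\Hom(\cP_{<0},\cM_0)=\Hom(\cP_{<0},\cP_{\geq0})=\Hom(\cM_0,\cP_{\geq0})=0.
\]

The weight $r$ parts of these modules $P$ are the representable $\cA$-modules, and their weight $r+1$ parts are shifts of the duals of the corepresentable ones. Each of the two families generates $\per\cA$. So $\cM_r$ and $\cM_{r+1}$ generate each other modulo $\cP_r$. Every module is an iterated extension of its weight parts. We thus obtain a semiorthogonal decomposition
\[
D^{\gr}_{\fd}(\cB)=\langle\,\cP_{\geq0},\ \cM_0,\ \cP_{<0}\,\rangle .
\]
The outer terms generate $\per^{\gr}\cB$, so the quotient is $\cM_0$.
\end{proof}

\subsection{Proof of the Main Theorem}

Let $\cA,\cA'$ be the directed categories of $f,g$, and let $\cB,\cB'$ be their trivial extensions. Fix a quasi-equivalence $\per\cB'\to\per\cB$, and let $X_j$ be the images of the objects of $\cB'$. They are spherical and $d\geq2$. By Lemma~\ref{lem:lift}, we may assume that they belong to $\per^{\gr}\cB$.

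The objects $X_j\langle r\rangle$ generate the graded derived category of $\cB$. Indeed, suppose that a graded module receives no morphism from any of their shifts. Then it receives none from the shifts of the $X_j$ after weights are forgotten, and so it is zero.

Let $\cC$ be a weight-graded minimal model of the full subcategory on the $X_j$. By the previous paragraph, $\cC$ and $\cB$ are graded Morita equivalent. Without its weights, $\cC$ is $A_\infty$-isomorphic to $\cB'$. By \eqref{eq:CY}, its weight grading is a dilation. So Theorem~\ref{thm:dilation}, applied to $g$, shows that $\cC\cong\cB'$ as weight-graded categories, once the $X_j$ are replaced by suitable weight shifts.

Hence $\cB$ and $\cB'$ have equivalent graded derived categories, compatibly with weight shifts. The equivalence preserves perfect modules, which are the compact objects. It preserves the finite-dimensional modules, which are the $M$ with $\dim\Hom^*(P,M)<\infty$ for all perfect $P$. Proposition~\ref{prop:happel} now gives
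\[
\cF(f)=\per\cA\simeq\per\cA'=\cF(g).
\]
By \ref{F3}, the Seifert forms are isomorphic over $\Z$. An isomorphism of Seifert forms intertwines the monodromies.\hfill$\Box$

\subsection{Proof of Corollary~\ref{cor:top}}

For $n\geq4$, the links of two isolated singularities in $\C^n$ are isotopic if their integral Seifert forms are isomorphic. This is a theorem of A.~Durfee \cite{Du} and M.~Kato \cite{Ka}. Near the origin, the pair $(\C^n,f^{-1}(0))$ is the cone over the link.\hfill$\Box$

\section{Plane curves: discarding the potential}\label{sec:curves}

This section proves Corollary~\ref{cor:curves}. Following \cite{DWZ}, a QP is \emph{rigid} if every potential on its quiver is cyclically equivalent to an element of the closed Jacobian ideal. We show that the QP of any divide of a singularity is rigid. Since rigidity will turn out to be a derived invariant, it is enough to check it on one divide for each topological type.

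\subsection{The QP of a divide}

Let $D$ be the divide of a real Morsification. N.~A'Campo \cite{AC} and S.~Gusein-Zade \cite{GZ} construct a distinguished basis indexed by the negative regions, the nodes and the positive regions of $D$, in this order. Its directed category is computed in \cite{S1}. The morphisms between a node and a region are spanned by their common corners, and they can be placed in degree one. The morphisms between two regions are spanned by their common edges, in degree two. The only non-trivial products count the triangular faces of the plane quiver $Q(D)$.

Thus, for $d=3$, the arrows of degree zero form $Q(D)$, and the potential $W(D)$ is the signed sum of the triangular faces, as in \cite[Section 6.4]{Ca}. The signs can be changed at will by rescaling arrows. The global orientation of $Q(D)$ is immaterial, since it is reversed when $f$ is replaced by $-f$.

\subsection{One convenient divide}

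We use Gusein-Zade's Chebyshev construction \cite{GZ}, in the form given in \cite{PC}, for all branches at once.

\begin{lemma}\label{lem:scannable}
Every plane curve singularity is topologically equivalent to one that has a real Morsification whose divide is scannable in the sense of \cite{FPST}.
\end{lemma}

\begin{proof}
Choose a representative whose branches have the form $x=\tau^m$, $y=\sum_{j\geq m}a_j\tau^j$, with real $a_j$. For small $s>0$, deform each branch to
\[
x=s(z^m+z^{-m}),\qquad y=\sum_ja_js^{j/m}(z^j+z^{-j}).
\]
These are power series in $\tau=s^{1/m}(z+z^{-1})$ and $s^{2/m}$, and at $s=0$ they give the original branch.

Write $x=2s\cos\theta$. If $\phi_A$ are the Puiseux roots of the singularity, then the sheets of the deformed curve are $y_A=\phi_A(se^{i\theta})+\bar\phi_A(se^{-i\theta})$, where the bar conjugates coefficients. For $A\ne B$, let $r>0$ be the order of $\Phi=\phi_A-\phi_B$. Fix a small $\varepsilon$. On the strip $|se^{\pm i\theta}|<\varepsilon$ we can write
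\[
\Phi(se^{i\theta})\big/\bar\Phi(se^{-i\theta})=e^{2i\alpha(\theta)},
\]
where $\alpha$ is real on the real axis and $\alpha'$ is close to $r$. Hence $\alpha$ is real only on the real axis, and all zeros of $y_A-y_B$ in the variable $\theta$ are real and simple.

This persists under a small real perturbation of the functions $y(\tau)$. After a generic one, all singular points are ordinary nodes with $|x|<2s$ and with two real branches. We have deformed the parametrization, so their number is the $\delta$-invariant. The result is therefore a real Morsification \cite[Lemma 2]{LS}. All sheets are real over $|x|<2s$, and all vertical tangents lie on the lines $x=\pm2s$. So the divide is scannable.
\end{proof}

\subsection{Rigidity}

\begin{proposition}\label{prop:rigid}
For the divide $D$ of any real Morsification, the QP $(Q(D),W(D))$ is rigid.
\end{proposition}

\begin{proof}
Let $\Pi$ be the uncompleted Ginzburg algebra of this QP. It is the $3$-Calabi--Yau completion of the Koszul dual of $\cA$, and Calabi--Yau completion respects Morita equivalence \cite{Ke}. So the Hochschild homology of $\Pi$ depends only on $\cF(f)$. Topologically equivalent plane curves are joined by a $\mu$-constant family. By \ref{F1}, $HH_0(\Pi)$ therefore depends only on the topological type.

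The algebra $\Pi$ lies in non-positive degrees. Hence $HH_0(\Pi)=J/[J,J]$, where $J=H^0(\Pi)$ is the uncompleted Jacobian algebra. Since $W(D)$ is cubic, this space is graded by path length, and its part of length zero has dimension $\mu$. Thus the QP is rigid if and only if $\dim HH_0(\Pi)=\mu$.

By Lemma~\ref{lem:scannable}, we may now assume that $D$ is scannable. In that case square moves, which are QP mutations, turn the QP into that of a plabic fence \cite[Sections 6.2 and 6.4]{Ca}. The latter is rigid \cite[Proposition 3.11]{CG}, and mutation preserves rigidity \cite[Corollary 6.11]{DWZ}.
\end{proof}

\begin{lemma}\label{lem:unique}
Any two rigid potentials on a quiver without loops or $2$-cycles are right-equivalent.
\end{lemma}

\begin{proof}
Work modulo $\m^N$. The potentials then form a finite-dimensional vector space, on which the algebraic group of right-equivalences acts. The tangent space to the orbit of $W$ is spanned by the elements $p\,\partial_aW$, where $p$ is a path parallel to the arrow $a$. If $W$ is rigid, this is the whole space, so the orbit is open. Hence two rigid potentials lie in one orbit.

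For each $N$, the equivalences between them modulo $\m^N$ form a non-empty coset of an algebraic group. The images of these cosets at any fixed order form a descending chain of closed sets, which stabilizes. So their inverse limit is non-empty.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:curves}}

By Proposition~\ref{prop:rigid} and \cite[Corollary 8.2]{DWZ}, the QP $(Q(D),W(D))$ is non-degenerate. So the mutations that lead from $Q(D)$ to $Q(D')$ lift to QP mutations. They produce a rigid potential on $Q(D')$. By Proposition~\ref{prop:rigid} and Lemma~\ref{lem:unique}, it is right-equivalent to $W(D')$. The Main Theorem now applies with $d=3$.\hfill$\Box$

\section{Further comments and examples}\label{sec:comments}

\subsection{An example in three variables}

Let $f=x^3+y^3+z^3$ and $d=4$. For the product Morsification, $\cA$ is the third tensor power of the directed category of type $A_2$. Its objects are the vertices of a cube. There is a morphism of degree $k$ between two comparable vertices that differ in $k$ coordinates. With the standard dilation, and with $q$ recording weights, the graded Euler matrix of $\cB_4(\cA)$ is
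\[
S+qS^{\mathsf T},\qquad S=\begin{pmatrix}1&-1\\0&1\end{pmatrix}^{\otimes3}.
\]
Its determinant is $(q-1)^2(q^2+q+1)^3$, the characteristic polynomial of the monodromy. By Theorem~\ref{thm:dilation}, any other dilation gives a diagonally conjugate matrix.

\subsection{Why one needs a singularity}

Theorem~\ref{thm:nograding} fails for general Lefschetz fibrations. The directed category of $x+x^{-1}$ on $\C^*$ is the Kronecker quiver, and its two arrows can be given different weights. Our proof does not apply to this function, because its critical points cannot be brought together in one isolated singularity. That collision is what produces the contradiction in Proposition~\ref{prop:vanish}.

\subsection{What the Calabi--Yau category remembers}

The trivial extension by the dual bimodule is Morita invariant. Thus $\cD_d(f)$ is determined by the $A_\infty$-category $\cF(f)$, and the Main Theorem is a converse to this fact. For $d=n+1$, it says that the monodromy of $f$ can be recovered from the subcategory split-generated by the vanishing cycles in the Fukaya category of the Milnor fiber of $f(x)+zw$. This is the categorical reconstruction problem that \cite[Section 8.3]{Ca} describes for plane curves.

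\end{document}
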